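# Exact boundaries of the planar and Ising stripe phases in ultrathin magnetic films with perpendicular anisotropy

Claude

*Autonomous unpublished manuscript*

**Abstract.** The zero temperature phase diagram of the 2D Heisenberg model with exchange $\delta$, dipolar interactions and perpendicular anisotropy $\eta$ has been studied with variational profiles and simulations. We locate the boundaries of its planar and Ising phases rigorously, allowing arbitrary two dimensional spin configurations. For $\delta\ge1$ we obtain the exact Spin Reorientation Transition (SRT) line. For $\delta\ge2$ we show that the transition is continuous and leads to canted Bloch stripes, whose onset amplitude, wave vector and energy we compute. For large $\delta$ we prove that periodic stripes with atomically sharp walls are the exact ground states above the threshold $\eta_I=\frac23\delta+3.724\ldots+o(1)$, and are not ground states below it. This corrects the earlier estimate $\eta_I\approx\frac12\delta+4.78$ at leading order.

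## I. Introduction

In ultrathin ferromagnetic films, exchange favors uniform order, the dipolar interaction favors domains, and a surface anisotropy can turn the magnetization out of the plane [1]. The standard model for this competition is

$$
\mathcal H=-\delta\sum_{\langle i,j\rangle}\vec S_i\cdot\vec S_j+\sum_{(i,j)}\left[\frac{\vec S_i\cdot\vec S_j}{r_{ij}^3}-3\frac{(\vec S_i\cdot\vec r_{ij})(\vec S_j\cdot\vec r_{ij})}{r_{ij}^5}\right]-\eta\sum_i(S_i^z)^2 ,\tag{1}
$$

with classical unit spins on the square lattice. The first sum runs over nearest neighbor pairs and the second over all pairs.

Yafet and Gyorgy [2] and Politi [3] treated straight stripes variationally, and Whitehead et al. [4] observed a canted phase in simulations. Pighín, Billoni, Stariolo and Cannas [5] combined trial profiles with Monte Carlo calculations to draw a zero temperature phase diagram. They found an SRT at $\eta\approx6.775-\pi^2/2\delta$ for large $\delta$, and a canted state above it for $\delta>2$. They placed the transition to Ising stripes at $\eta\approx\delta/2+4.78$ by setting a variational wall width equal to one lattice spacing. Their diagram assumes straight domains and Bloch walls.

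Rigorous work has concerned related models. For Ising spins, periodic stripes were shown to be optimal in one dimension [6], in two dimensions for interactions decaying faster than $r^{-4}$ near the ferromagnetic transition [7], and for dipolar interactions among patterns with straight walls [8]. Knüpfer, Muratov and Nolte [9] found the energy scaling of continuum films. Recently Reggiani [10] proved that lamellae minimize continuum sharp interface energies with Coulomb or Yukawa repulsion. For a spin chain without dipolar interactions, a sharp wall is known to be locally stable when $\eta/\delta>2/3$ [11,12]. None of these results identifies the ground state of Eq. (1) at finite anisotropy.

In this work we determine both ends of the phase diagram with no assumption on the shape of domains or walls. Section II gives the energy of a general configuration. Section III locates the SRT, describes the state just above it, and derives our main result, the boundary of the Ising phase. Section IV contains the conclusions. The longer parts of the proofs are in Appendices A–D.

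## II. Energy of arbitrary magnetization patterns

We consider all configurations on $\mathbb Z^2$ that are periodic, with any period. Write $\vec S=(v,u)$, with $u=S^z$ and $v\in\mathbb R^2$, and let $\rho=|v|$. The symbol $\langle\cdot\rangle$ is the spatial average, and $\langle\cdot\rangle_{\rm b}$ is the sum over bonds divided by the number of sites. A prime marks the second site $x+e_\mu$ of a bond, and $\Delta_zu=u_{x+z}-u_x$. Positive constants $c,C$ may change from line to line.

The energy per spin, measured from the perpendicular ferromagnet, is

$$
E=\delta\langle1-\vec S\cdot\vec S'\rangle_{\rm b}+(\eta-\eta_0)\langle\rho^2\rangle+D_\perp(u)+D_\parallel(v),\tag{2}
$$

where $\eta_0=\frac34\sum_{z\ne0}|z|^{-3}=6.7752\ldots$ and

$$
D_\perp=-\frac14\sum_{z\neq0}\frac{\langle(\Delta_zu)^2\rangle}{|z|^3},\qquad
D_\parallel=\frac14\sum_{z\ne0}\frac{\langle3(\hat z\cdot\Delta_zv)^2-|\Delta_zv|^2\rangle}{|z|^3}.
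$$

Here $\hat z=z/|z|$. Let $E_0$ be the infimum of $E$, which is the ground state energy in the thermodynamic limit. A ground state is a configuration that attains it.

The planar ferromagnet has $E=\eta-\eta_0$. With $\gamma(k)=2-\cos k_1-\cos k_2$,

$$
E-(\eta-\eta_0)=\sum_k\left[A(k)-\eta+\eta_0\right]|\hat u_k|^2+\sum_k\hat v_k^\dagger W(k)\hat v_k ,\tag{3}
$$

$$
A=\delta\gamma-\frac12\sum_{z\ne0}\frac{1-\cos k\cdot z}{|z|^3},\qquad
W=\delta\gamma+\frac12\sum_{z\ne0}\frac{1-\cos k\cdot z}{|z|^3}\,(3\hat z\hat z^T-1).
$$

Poisson summation gives the couplings between lattice lines at distance $n$:

$$
J(n)=\sum_m\frac1{(n^2+m^2)^{3/2}}=\frac2{n^2}+\frac{8\pi}n\sum_{l\ge1}lK_1(2\pi ln),
$$

$$
\tilde J(n)=\sum_m\frac{n^2-2m^2}{(n^2+m^2)^{5/2}}=16\pi^2\sum_{l\ge1}l^2K_0(2\pi ln)>0 .
$$

On an axis we have $A(k,0)=a(k)$ and $W_{22}(k,0)=a_\parallel(k)$, where

$$
a(k)=\delta(1-\cos k)-\sum_{n\ge1}J(n)(1-\cos nk),\tag{4}
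$$

and $a_\parallel$ is the same expression with $\tilde J$ in place of $J$. The matrix $W(k,0)$ is diagonal, and $W_{11}-W_{22}=\sum_n(J+2\tilde J)(1-\cos nk)>0$ for $k\neq0$. Appendix A shows that for all wave vectors

$$
W(k)\ge(\delta-0.9)\,\gamma(k).\tag{5}
$$

## III. Zero temperature phase diagram

### A. Small values of $\eta$: the SRT line

**Theorem 1.** *Let $\delta\ge1$. Then $a(k)$ has a unique minimizer $k_0$ in $(0,\pi]$. The planar ferromagnet is a ground state if and only if*

$$
\eta\le\eta_{SRT}\equiv\eta_0+a(k_0).\tag{6}
$$

*For $\eta<\eta_{SRT}$ the only ground states are planar ferromagnets.*

The proof follows the Luttinger–Tisza method [13], so we must find the minimum of $A$. With $\vartheta_t(k)=\sum_ne^{-tn^2}\cos nk$,

$$
A=\delta\gamma+\text{const}+\pi^{-1/2}\int_0^\infty t^{1/2}\left[\vartheta_t(k_1)\vartheta_t(k_2)-1\right]dt .
$$

By Jacobi's triple product, $\vartheta_t$ is a product of positive increasing affine functions of $\cos k$. It is therefore strictly convex and strictly log-concave in $\cos k$.

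At fixed $\cos k_1+\cos k_2$, log-concavity makes $A$ smallest when the two cosines are as far apart as possible. Up to symmetry, the minimizers thus have $k_2=0$ or $k_1=\pi$. On the line $k_1=\pi$, $A$ is convex in $\cos k_2$. Its slope at $k_2=0$ is

$$
-\delta+4\pi\sum_{n\ge1}\sum_{l=1,3,\ldots}nl\,K_1(\pi nl)=-\delta+0.45\ldots<0,
$$

so the minimum on that line is also at $k_2=0$. On the axis, strict convexity gives a unique minimizer, and $k_0>0$ because $a'(0^+)=-\pi$.

For $\eta\le\eta_{SRT}$ both sums in Eq. (3) are nonnegative. If the inequality is strict, they vanish only for $u=0$ and constant $v$. For $\eta>\eta_{SRT}$ take

$$
u=\alpha\cos kx_1,\qquad v=(0,\sqrt{1-u^2}),\tag{7}
$$

with $k$ a rational multiple of $2\pi$ close to $k_0$. The first sum is then negative and of order $\alpha^2$, and the second is $O(\alpha^4)$. This proves the theorem.

For large $\delta$, Eq. (6) gives $\eta_{SRT}=\eta_0-\pi^2/[2(\delta+0.975\ldots)]+O(\delta^{-3})$.

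### B. Close to the SRT: the canted state

**Theorem 2.** *Let $\delta\ge2$, $B=a_\parallel(2k_0)$ and $\epsilon=\eta-\eta_{SRT}\to0^+$. Then*

$$
E_0=\eta-\eta_0-2\epsilon^2/B+o(\epsilon^2).\tag{8}
$$

*Take any configurations with $E\le E_0+o(\epsilon^2)$, viewed from a uniformly random site. Every limit in distribution of $(u/\sqrt\epsilon,\,v)$ is supported on the canted Bloch stripes*

$$
U_x=\sqrt{8/B}\,\cos(k_0x_\mu+\phi),\qquad v=\text{constant unit vector}\perp e_\mu,\qquad\mu\in\{1,2\}.
$$

For $\delta\ge2$ we have $a'(\pi/2)>0$, so $k_0<\pi/2$. The four minima $\pm k_0e_\mu$ of $A$ are nondegenerate. Along the axis this follows from convexity. Across it, log-concavity gives $\partial A/\partial\cos k_2<\partial A/\partial\cos k_1=0$ at $(k_0,0)$.

Write the right side of Eq. (3) as $Q-\epsilon\langle u^2\rangle$, with $Q\ge0$. For the profile (7) with $\alpha^2=8\epsilon/B$ and $|k-k_0|\le\epsilon$, it equals $-\epsilon\alpha^2/2+B\alpha^4/32+O(\epsilon^3)$. This is the upper bound in Eq. (8).

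For the lower bound we first show that $\langle u^4\rangle\le CQ$. Consider the difference operators $L_0=\Delta_{e_1}\Delta_{e_2}$ and $L_1=-\nabla^2_{\rm lattice}-2(1-\cos k_0)$. Their symbols vanish at the four minima, so $\langle(L_iu)^2\rangle\le CQ$. On $\mathbb Z^2$, and on a $5\times5$ box, their common kernel consists of the functions

$$
U=\alpha_1\cos(k_0x_1+\phi_1)+\alpha_2\cos(k_0x_2+\phi_2).\tag{9}
$$

On a box we can thus write $u=U+r$, with $U$ bounded and $\|r\|^2\le C\sum_i\|L_iu\|^2$. The five frequencies $0,\pm k_0,\pm2k_0$ are distinct, so $U^2$ is constant on the box only if $U=0$. By homogeneity, $\|U\|^4\le C\sum_\mu\|\Delta_{e_\mu}U^2\|^2$. Also $|\Delta_{e_\mu}u^2|\le2|\Delta_{e_\mu}v|$. Hence

$$
u_x^4\le C\sum_\mu\|\Delta_{e_\mu}v\|^2+C\sum_i\|L_iu\|^2 ,
$$

with norms taken over the box around $x$. Averaging and using Eq. (5) proves the claim. Since $Q\le\epsilon\langle u^2\rangle$ for the configurations in the theorem, both $Q$ and $\langle u^4\rangle$ are $O(\epsilon^2)$.

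The fields $u/\sqrt\epsilon$, $v$ and $\xi_\mu=\Delta_{e_\mu}v/\epsilon$ therefore have stationary subsequential limits, and $\langle u^2\rangle/\epsilon$ converges along them. In the limit, $U$ has the form (9) and $v$ is a constant unit vector $\hat n$. The unit length of the spins gives $2\hat n\cdot\xi_\mu=-\Delta_{e_\mu}U^2$.

The last sum in Eq. (3), divided by $\epsilon^2$, is the quadratic form of the fields $\xi_\mu$ with multiplier $W/2\gamma$. After the multiplier is cut off near $k=0$, this form is lower semicontinuous: approximate its square root uniformly by trigonometric polynomials and apply Fatou's lemma.

In the limit we keep only the spectral atoms at the eight nonzero wave vectors $q$ of $U^2$. By the Cauchy–Schwarz inequality, each contributes at least the expectation of $|\widehat{U^2}_q|^2/(4\hat n^TW(q)^{-1}\hat n)$. The amplitudes are $\alpha_\mu^2/4$ at $\pm2k_0e_\mu$ and $\alpha_1\alpha_2/2$ at $(\pm k_0,\pm k_0)$. Thus

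$$
\liminf\frac{Q-\epsilon\langle u^2\rangle}{\epsilon^2}\ge\mathbb E\left[-\frac{\alpha_1^2+\alpha_2^2}2+\frac{B_1\alpha_1^4+B_2\alpha_2^4}{32}+\frac{B_d}4\alpha_1^2\alpha_2^2\right].
$$

Here $B_\mu\ge B$, with equality only if $\hat n\perp e_\mu$. By Eq. (5),

$$
B_d=2(\delta-0.9)(1-\cos k_0)>\delta(1-\cos k_0)\ge B/4 .
$$

The bracket is therefore at least $-2/B$. Equality requires a single mode with $\alpha_\mu^2=8/B$ and $\hat n\perp e_\mu$. This proves the theorem.

### C. Large values of $\eta$: Ising stripes

Let $E_d$ be the energy of Ising stripes ($u=\pm1$) of integer width $d$ parallel to an axis, and let $E_*=\min_dE_d$. Neither depends on $\eta$. The optimal width is of order $e^{\delta/2}$ (Appendix C).

**Theorem 3.** *For every sufficiently large $\delta$ there is a threshold $\eta_I$ with the following properties.*

1. *For $\eta>\eta_I$, the ground states are exactly the Ising stripes with $E_d=E_*$.*
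2. *For $\eta<\eta_I$, $E_0<E_*$ and no configuration with $v\equiv0$ is a ground state.*
3. *As $\delta\to\infty$, $\eta_I=\frac23\delta+c_I+o(1)$, where*

$$
c_I=\eta_0-\sum_{m\ge1}J(m)(1-9^{-m})+\sum_{m\ge1}\tilde J(m)\left[1-3^{-m}\left(1+\tfrac{4m}3\right)\right]=3.724\ldots\tag{10}
$$

We first identify the instability. Let $\sigma=\operatorname{sign}u$, with $\sigma=1$ where $u=0$. Since $u=\sigma(1-\rho^2/2)+O(\rho^4)$,

$$
D_\perp(u)=D_\perp(\sigma)+\langle V\rho^2\rangle+O(\langle\rho^4\rangle),\qquad V_x=\sum_{z:\,\sigma_{x+z}\ne\sigma_x}|z|^{-3}.\tag{11}
$$

At the $n$th site from an isolated straight wall, $V=V_n=\sum_{m\ge n}J(m)$. Tilt the spins on both sides of the wall by the decaying mode of the chain [11,12],

$$
v=3^{-n}v_0 .\tag{12}
$$

Then $\sum\rho^2=|v_0|^2/4$ per unit length. In these units, the second order energy has four parts:

- The exchange term gives $-2\delta/3$.
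- The local term gives $\eta-\eta_0$.
- The potential $V$ gives the first sum in Eq. (10).
- $D_\parallel$ gives at least minus the second sum, with equality when $v_0$ is parallel to the wall.

The smallest total is $\eta-\frac23\delta-c_I$. For optimal stripes the other walls change it by $o(1)$. Hence, for any $\epsilon>0$ and large $\delta$, $E_0<E_*$ at $\eta=\frac23\delta+c_I-\epsilon$.

The converse does not follow from local stability. A diagonal wall, for example, has twice the exchange between successive lines and relaxes up to $\eta\approx4\delta/3$. We must show that such relaxation never pays for bending the walls.

In Appendix C we define a functional $I(\sigma)$ and a density $n_0$ of wall defects. For any small fixed $c_0>0$ and large $\delta$ we prove

$$
E(\sigma)\ge I(\sigma)\ge E_*+\tfrac12c_0n_0 ,\tag{13}
$$

and that $E(\sigma)=E_*$ only for optimal stripes. In Appendix D we prove that, at $\eta=\frac23\delta+c_I+\epsilon$ and for a suitable $c_0$, every Heisenberg configuration satisfies

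$$
E\ge I(\sigma)+\tfrac14\epsilon\langle\rho^2\rangle-o(1)\,n_0 ,\tag{14}
$$

where $o(1)\to0$ uniformly as $\delta\to\infty$. Together these give $E_0=E_*$ at that value of $\eta$.

The energy (2) is nondecreasing in $\eta$, so the values with $E_0=E_*$ form a half line $[\eta_I,\infty)$. The two estimates locate $\eta_I$ as in statement 3. For $\eta>\eta_I$ we have $E\ge E_*+(\eta-\eta_I)\langle\rho^2\rangle$, which with the equality case of Eq. (13) gives statement 1. Statement 2 follows from Eq. (13).

## IV. Discussion and conclusions

For large $\delta$ the model has three ground state regimes. It is a planar ferromagnet up to $\eta_{SRT}$, and it forms periodic Ising stripes above $\eta_I$. Between the two lines, neither planar nor perpendicular configurations minimize the energy. These statements hold against all competitors, including bubbles, mazes, oblique stripes and Néel walls.

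Theorems 1 and 2 establish the SRT and the canted state proposed in Ref. [5], and fix their parameters exactly. Theorem 3 changes the Ising boundary. The asymptote $\frac23\delta+3.72$ crosses the earlier line near $\delta=6.3$, so the two are close at couplings accessible to simulations. At $\delta=100$, the value estimated in Ref. [5] for Fe films, they give $70.4$ and $54.8$ respectively.

Some questions remain open. We have no explicit value for the smallest $\delta$ covered by Theorem 3. Theorem 2 describes the pattern on any fixed length scale as $\epsilon\to0$, and does not assert long range order at fixed $\epsilon$. The ground state in the interior of the intermediate regime, where the stripe width varies with $\eta$, is not determined here.

## Appendix A: Stiffness of the in-plane component

We use the Ewald representation

$$
\frac{3\hat z\hat z^T-1}{|z|^3}=\frac2{\sqrt\pi}\int_0^\infty t^{1/2}(2t\,zz^T-1)e^{-t|z|^2}dt
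$$

and bound $e^T(W-\delta\gamma)e$ for a unit vector $e$.

For $t>1$ we drop the positive term $2t\,zz^T$ and use $t^{1/2}\le(1+t)/2$. After symmetrizing, $1-\cos k\cdot z$ is bounded by $\sum_\mu z_\mu^2(1-\cos k_\mu)$. This part is at least

$$
-\frac{\gamma}{2\sqrt\pi}\sum_{z\ne0}e^{-|z|^2}\left(1+\frac1{2|z|^2}\right)\ge-0.86\,\gamma .
$$

For $t<1$, Poisson summation gives

$$
\frac{\sqrt\pi}2\int_0^1\frac{dt}{t^{3/2}}\sum_{G\in2\pi\mathbb Z^2}\left[f(G+k)-f(G)\right],\qquad f(q)=(e\cdot q)^2e^{-|q|^2/4t}.
$$

The term $G=0$ is nonnegative. The arithmetic–geometric mean inequality gives

$$
\tfrac12[f(G+k)+f(G-k)]\ge e^{-(|G|^2+|k|^2)/4t}\left[(e\cdot G)^2-|k|^2\right]\ge f(G)-|k|^2\left(1+\frac{|G|^2}{4t}\right)e^{-|G|^2/4t}.
$$

For $G\ne0$ the resulting integrand is largest in modulus at $t=1$, so this part is at least $-0.0021|k|^2$. Since $|k|^2\le\pi^2\gamma/2$ in the Brillouin zone, it is at least $-0.011\gamma$. Adding the two parts proves Eq. (5).

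## Appendix B: An inequality for one bond

The following is a lattice counterpart of the Bogomolny bound for a wall. Define

$$
\Lambda(p)=1-\sqrt{1-p^2},\qquad G_p(u)=pu\qquad(0\le p\le\tfrac45),
$$

$$
\Lambda(p)=\frac{4p-2}3,\qquad G_p(u)=pu-\frac{5p-4}6\,u(1-u^2)\qquad(\tfrac45\le p\le1).
$$

Extend $\Lambda$ as an even function of $p$ and $G_p$ as an odd one. Both are Lipschitz in $p$, and $\Lambda$ is convex. For any two unit spins we claim that

$$
g\equiv1-\vec S\cdot\vec S'+\tfrac12\Lambda(p)(\rho^2+\rho'^2)-G_p(u')+G_p(u)\ge0,\tag{B1}
$$

$$
g\ge c(\rho^4+\rho'^4)\qquad\text{if }|p|\ge0.9 .\tag{B2}
$$

It is enough to take $p\ge0$, $u'\ge u$, and $v,v'$ pointing the same way. Write $u=\sin(\alpha-\beta)$ and $u'=\sin(\alpha+\beta)$, with $|\alpha|+\beta\le\pi/2$. Put $X=\cos\alpha$, $Z=\sin\beta$ and $y=XZ$. Then

$$
1-\vec S\cdot\vec S'=2Z^2,\qquad u'-u=2y,\qquad\tfrac12(\rho^2+\rho'^2)=X^2+Z^2-2y^2 .
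$$

The last quantity is at least $X^2-Z^2$. For $p\le4/5$ this gives $g\ge\Lambda X^2+(2-\Lambda)Z^2-2pXZ\ge0$, because $\Lambda(2-\Lambda)=p^2$.

For $p=1$, substitution gives

$$
3g=(2+3y)X^2+(8+3y)Z^2-8y-4y^2-4y^3 .
$$

If $y\le2/3$, write this as

$$
\left(\sqrt{2+3y}\,X-\sqrt{8+3y}\,Z\right)^2+2y\left[\sqrt{(2+3y)(8+3y)}-(4+2y+2y^2)\right].
$$

The squares of the two terms in the last bracket differ by $y(14-11y-8y^2-4y^3)\ge y$. Hence $g\ge c(X^2+Z^2)^2$.

If $y\ge2/3$, the expression decreases with $X\le1$ at fixed $y$. Thus $3g\ge(1-y)^2(2-y)$, while $\frac12(\rho^2+\rho'^2)\le1-y^2$.

This proves (B1) and (B2) at $p=1$. For $4/5<p<1$, $g$ is the convex combination of its values at $p=1$ and $p=4/5$, with weight $5p-4$ on the former. The claims follow.

We need three consequences.

*(i) Oblique directions.* Let $p_1\ge p_2\ge0$ lie on the unit circle. Then $\Lambda(p_1)+\Lambda(p_2)$ equals $(1+p_1)/3$ if $p_1\ge4/5$, and $2-p_1-p_2\le3/5$ otherwise. By convexity,

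$$
\Lambda(p_1)+\Lambda(p_2)\le\tfrac23|\vec p\,|\qquad\text{for }|\vec p\,|\le1 .\tag{B3}
$$

The sum is at most $0.64$ if also $|p_1|,|p_2|\le0.91$.

*(ii) Bonds normal to a wall.* At $p=1$, up to $O(\rho^4+\rho'^4)$, $g$ equals

$$
\tfrac16|3v-v'|^2,\qquad\tfrac12|v-v'|^2,\qquad\tfrac16|v-3v'|^2
$$

for $(\sigma,\sigma')=(-,-),\ (-,+),\ (+,+)$ respectively. By (B2), $g$ is at least a constant times the corresponding form whenever $p\ge0.9$.

*(iii) Bonds along a wall.* For $|p|\le2/5$, applying (B1) to $2p$ gives $g\ge\frac14|v-v'|^2-p^2(\rho^2+\rho'^2)$.

## Appendix C: Energy of patterns with sharp walls

Constants in this appendix and the next do not depend on $\delta$. Extend $\sigma$ to the plane as a constant on each unit square. A *wall edge* is an edge between squares of opposite sign, and we identify it with the bond $b$ that crosses it. Put $s_b=(\sigma'-\sigma)/2$, and let $\langle\cdot\rangle_{\rm w}$ be the sum over wall edges per site. A *corner* is a point where perpendicular wall edges meet, and $n_c$ is the density of corners.

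### 1. Continuum representation

Let $Y_\lambda(r)=K_0(\lambda r)/2\pi$ be the kernel of $(\lambda^2-\nabla^2)^{-1}$. The integral representation of $K_1$ gives

$$
J(n)=\int_0^\infty\nu(\lambda)e^{-\lambda n}d\lambda,\qquad\nu=2\sum_{l\in\mathbb Z}(\lambda^2-4\pi^2l^2)_+^{1/2}.
$$

Define

$$
\mathcal K=\int_0^\infty\omega(\lambda)Y_\lambda\,d\lambda,\qquad\omega=2\lambda\,\nu(\lambda)\,\frac{(\lambda/2)^2}{\sinh^2(\lambda/2)} .
$$

The weight $\omega$ is positive, decays exponentially, and equals $4\lambda^2+O(\lambda^4)$. Hence $\mathcal K$ is integrable and $\mathcal K(r)=r^{-3}+O(r^{-5})$.

For $z\ne0$, let $T(z)$ be $|z|^{-3}$ minus the mean of $\mathcal K$ between the unit squares at $0$ and $z$. Then $T=O(|z|^{-5})$, and $T$ has the symmetries of the square. The integral of $Y_\lambda$ along a line at distance $x$ is $e^{-\lambda x}/2\lambda$, so our choice of $\omega$ gives $\sum_mT(n,m)=0$ for $n\neq0$.

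Let $\tilde D=-\frac14\int\mathcal K(z)\langle(\Delta_z\sigma)^2\rangle dz$. Passing to Fourier variables and using the vanishing line sums,

$$
D_\perp(\sigma)-\tilde D=\frac18\sum_zT(z)\left\langle(\Delta_{z_1e_1}\Delta_{z_2e_2}\sigma)^2\right\rangle .
$$

The double difference vanishes unless its rectangle contains a corner, as in the corner energies of Ref. [14]. Its mean square is therefore at most $16|z_1z_2|n_c$, and

$$
|D_\perp(\sigma)-\tilde D|\le C_Kn_c ,\tag{C1}
$$

with a constant $C_K\ge1$.

### 2. The wall field

We use the splitting of the Yukawa kernel introduced by Reggiani [10]. For a length $h$, and with $c_\lambda=\cosh(\lambda h/2)$,

$$
\frac1{k^2+\lambda^2}=\hat M_\lambda(k)+\frac{\cos^2(h|k|/2)}{c_\lambda^2(k^2+\lambda^2)},\qquad
M_\lambda(r)=\frac1{4\pi c_\lambda^2}\int_r^h\frac{\cosh\lambda(h-x)}{\sqrt{x^2-r^2}}\,dx,
$$

and $M_\lambda=0$ for $r>h$. To check this, note that by Abel inversion the integral of $M_\lambda$ along a line at distance $x<h$ is $\sinh\lambda(h-x)/(4\lambda c_\lambda^2)$. This function has the required one dimensional transform.

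Put $M=\int\omega M_\lambda d\lambda$ and $N(r)=r^{-1}\int_r^hM(s)s\,ds$. Since $e^{-\lambda x}/8\le\cosh\lambda(h-x)/4c_\lambda^2\le e^{-\lambda x}$, we have $0\le M\le2\mathcal K$, and $M\ge c/r^3$ for $1\le r\le0.9h$. Consequently

$$
N\le\frac C{r(1+r)},\qquad|N'|\le\frac C{r^3}\ \ (r\ge1),\qquad N\ge\frac c{r^2}\ \ (1\le r\le0.81h).\tag{C2}
$$

Define the field

$$
F(x)=\frac12\int N(|\xi|)\,\hat\xi\,\sigma(x+\xi)\,d\xi .
$$

In $(\Delta_z\sigma)^2$, write one factor as $\int_0^1z\cdot\nabla\sigma(x+tz)dt$ and change variables. This gives

$$
\frac14\int M(z)\langle(\Delta_z\sigma)^2\rangle dz=\langle F\cdot\nabla\sigma\rangle=2\langle s_bF_b\rangle_{\rm w},
$$

where $F_b$ is the component of $F$ along the bond $b$, averaged over the edge that $b$ crosses. A related bound of dipolar energy by wall length appears in Ref. [9].

The largest value of $|F|$ occurs at an isolated straight wall. It is

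$$
\int_0^\infty\omega\,\frac{\sinh\lambda h-\lambda h}{4\lambda^3c_\lambda^2}\,d\lambda=2\ln h+O(1).
$$

We choose $h$ so that this equals $\delta$. Then $h$ is of order $e^{\delta/2}$, and

$$
|F|\le\delta,\qquad t_b\equiv\delta-s_bF_b\ge0 .
$$

By (C2), $F$ changes by at most $C$ over a distance $2$. It changes by at most $C/\ell$ if the shift leaves $\sigma$ unchanged within distance $\ell$.

With $w=\cos(h|\nabla|/2)\,\sigma$ and $\bar\omega=\omega/2c_\lambda^2$, we obtain

$$
\tilde D+2\langle s_bF_b\rangle_{\rm w}=\mathcal P-P_0,\qquad\mathcal P=\int\bar\omega\,\langle w\,Y_\lambda w\rangle\,d\lambda,\qquad P_0=\int\frac{\bar\omega}{\lambda^2}\,d\lambda .\tag{C3}
$$

Note that $\int\bar\omega\,d\lambda\le Ch^{-3}$. The functional in Eq. (13) is

$$
I(\sigma)=D_\perp(\sigma)+2\left\langle s_bF_b+\min(t_b,2C_K)\right\rangle_{\rm w}.\tag{C4}
$$

Since $E(\sigma)=D_\perp(\sigma)+2\delta\langle1\rangle_{\rm w}$, we have $E(\sigma)\ge I(\sigma)$.

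A *defect* is a wall edge with $t_b\ge c_0$, and $n_0$ is the density of defects. For small $c_0$ and large $\delta$ two facts hold.

**(a)** *Every corner is an end of an edge with $t_b\ge\delta/4$.* Indeed, one component of $F$ at the corner has modulus at most $\delta/\sqrt2$.

**(b)** *If a lattice line crosses two walls at distance $d<h/2$, there is a defect within distance $10d$.* By (a) we may assume that the walls nearby are straight and parallel, say normal to $e_1$. Choose two adjacent domains, the narrower of which has width $d'\le d$, and consider the outer wall of the narrower one. There $t_b$ is the edge average of $\int N|\hat\xi_1|\,d\xi$, taken over the set where $\sigma$ differs from an isolated wall. This set contains a rectangle $d'<\pm\xi_1<5d'/4$, $|\xi_2|<d'$. By (C2), $t_b\ge c$.

Use half of the contribution of the defects in (C4) to cancel the error (C1), which is possible by (a). This leaves

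$$
I(\sigma)+P_0\ge\mathcal P+2\langle t_b\mathbf 1_{t_b<c_0}\rangle_{\rm w}+c_0n_0 .\tag{C5}
$$

### 3. Comparison with stripes

The operator $\cos(h|\nabla|/2)$ is a wave propagator, so $w(x)$ depends only on $\sigma$ within distance $h/2$. Where $\sigma$ depends only on $x_1$, it gives $w=\frac12[\sigma(x_1+h/2)+\sigma(x_1-h/2)]$.

Consider parallel walls with all spacings at least $h/2$. In a domain of width $d$, $w$ equals $\sigma\operatorname{sign}(d-h)$ on a central interval of length $|d-h|$ and vanishes elsewhere. A wall between domains of widths $d,d'$ has $t_b=\tau(d)+\tau(d')$, where $\tau(d)=\int_{\xi_1>d}N\hat\xi_1d\xi$.

Let $\varphi_{\lambda,d}$ solve $\lambda^2\varphi-\varphi''=w$ across the domain, with $\varphi=0$ on its two walls. Put $P(d)=\int\bar\omega\int w\,\varphi_{\lambda,d}\,dx_1d\lambda$. For periodic stripes $Y_\lambda w=\varphi_{\lambda,d}$ by antisymmetry. Hence, for integer $d\ge h/2$,

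$$
P(d)+4\tau(d)=d(E_d+P_0)\ge\kappa d,\qquad\kappa\equiv E_*+P_0 .\tag{C6}
$$

By (C3), $\kappa\ge0$. For $d=\lceil h\rceil$ we have $\tau=0$, the source $w$ has mass less than one, and the Green function is at most $d/4$. Therefore

$$
0\le\kappa\le Ch^{-3}.\tag{C7}
$$

For a general pattern we use the variational bound

$$
\langle w\,Y_\lambda w\rangle\ge\left\langle2w\varphi-|\nabla\varphi|^2-\lambda^2\varphi^2\right\rangle ,\tag{C8}
$$

with a test function built domain by domain. This plays the role of the chessboard estimate of Ref. [6]. Let $\Omega$ be the set of points at distance at least $h$ from all walls. Let $\ell(x)$ be the distance from $x$ to the union of $\Omega$ and the defects. The test function has two parts with disjoint supports.

*Near $\Omega$.* Put $\zeta=(1-4\operatorname{dist}(x,\Omega)/h)_+$. On the support of $\zeta$ we have $w=\sigma$. For $1\le\lambda h\le2$ take $\varphi=h^2\sigma\zeta^2/68$, and for other $\lambda$ take zero. The integrand of (C8) is then at least $h^2\zeta^2/68$, so this part contributes at least $(c/h)\langle\zeta^2\rangle$ to $\mathcal P$.

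*Far from $\Omega$ and from defects.* Suppose $\ell(x)\ge10h$. By (a), the walls in the square of half side $7h$ around $x$ are straight and parallel. By (b) and the definition of $\Omega$, the domains that meet the square of half side $2h$ have widths in $[h/2,2h)$. Take

$$
\varphi=\chi\,\alpha_d\,\varphi_{\lambda,d},\qquad\chi=\min\left\{1,\frac{(\ell-10h)_+}h\right\},\qquad\alpha_d=\min\left\{1,\frac{\kappa d}{P(d)}\right\},
$$

where $d$ is the local width, and $\alpha_d=1$ if $P(d)=0$. This function is Lipschitz, since it vanishes on the walls.

Divide the support of $\chi$ into cross sections that run perpendicularly from wall to wall. A section on which $\chi=1$ contributes

$$
(2\alpha_d-\alpha_d^2)P(d)\ge\min\{P(d),\kappa d\}.
$$

Its two walls supply a further $4\tau(d)$ in (C5). By (C6), the total is at least $\kappa d$.

On any other section, $w\varphi\ge0$ and $|\nabla\chi|\le1/h$. Poincaré's inequality then bounds its contribution below by $-C\alpha_d^2P(d)\ge-C\kappa d$.

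All points not covered by sections of the first kind have $\ell\le13h$. Their area fraction is at most $C(h^2n_0+\langle\zeta^2\rangle)$, because $\zeta\ge1/2$ on a disc of radius $h/8$ around each point of $\Omega$. Using (C7),

$$
I(\sigma)\ge E_*+\left(c_0-\frac Ch\right)n_0+\left(\frac ch-\frac C{h^3}\right)\langle\zeta^2\rangle .
$$

This proves Eq. (13).

If $E(\sigma)=E_*$, there are no defects and $\Omega$ is empty. All walls are then parallel lines, with spacings in $[h/2,2h)$. Repeating the bound with $\alpha_d=1$ shows that every width is optimal and that (C8) is an equality for almost every $\lambda$. Equality requires $\varphi'$ to be continuous across each wall. The slope of $\varphi_{\lambda,d}$ at a wall is, up to its orientation,

$$
\lambda^{-1}\left[c_\lambda\tanh(\lambda d/2)-\sinh(\lambda h/2)\right],
$$

which is strictly increasing in $d$. Hence all widths are equal.

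## Appendix D: Reduction of Heisenberg spins to their signs

We prove Eq. (14). Fix $\epsilon>0$ and put $\eta=\frac23\delta+c_I+\epsilon$. We choose a large integer $R$ and a small $c_0$ depending on $\epsilon$, and then let $\delta\to\infty$. Constants $C_R$ may depend on these choices.

### 1. Choice of the bond parameters

Call a wall edge *regular* if there is no defect within distance $200R$. By (a) and (b), the only wall within $10R$ of a regular edge is the straight line through it.

The *segment* of a regular edge consists of the $8R$ nearest sites on the lattice line that crosses it. Its *window* consists of the sites at most $5R$ from the wall and at most $R$ from that line. Distinct segments are disjoint. A site outside all segments is either at least $4R-1$ from all walls or within $210R$ of a defect.

Define $f_b$ on bonds as follows.

- On wall edges, $f_b=F_b+s_b\min(t_b,2C_K)$. This equals $s_b\delta$ on regular edges.
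- On a bond inside the segment of an edge $b_0$, at distance $r$ from it, $f_b=F_b+\theta(r)(s_{b_0}\delta-F_b)$. Here $\theta=\min\{1,(2-r/R)_+\}$.
- On all other bonds, $f_b=F_b$.

Then $p_b=f_b/\delta$ lies in $[-1,1]$. Let $g_b$ be the quantity (B1) with $p=p_b$. We sum its definition over bonds and sum the part $G_p(u)-p\sigma=O(\rho^2)$ by parts. With Eqs. (2), (11) and (C4), this gives

$$
E-I(\sigma)=\delta\langle g\rangle_{\rm b}+\langle(\Gamma+\beta)\rho^2\rangle+\mathcal Q+O(\langle\rho^4\rangle),\tag{D1}
$$

where

$$
\Gamma_x=\delta\Big[\frac23-\frac12\sum_{b\ni x}\Lambda(p_b)\Big],\qquad|\beta_x|\le2\sum_\mu|f_{x,x+e_\mu}-f_{x-e_\mu,x}|,
$$

$$
\mathcal Q=\langle(c_I+\epsilon-\eta_0+V)\rho^2\rangle+D_\parallel(v).
$$

### 2. Bounds at each site

In a window, the variation bounds on $F$ show that its normal component differs from $s_{b_0}\delta$ by at most $C\ln R$. On the edge itself, $|F|\le\delta$ and $t_{b_0}<c_0$ bound the mean tangential component by $\sqrt{2\delta c_0}$. Thus, for large $\delta$, normal bonds in the window have $s_{b_0}p_b\ge0.9$ and tangential bonds have $p_b^2\le4c_0/\delta$.

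We obtain three bounds.

1. At every site, $\Gamma\ge-C_R$ and $|\beta|\le C_R$. This follows from (B3), since each adjacent $f_b$ is within $C_R$ of the corresponding component of $F(x)$.
2. In a segment, $\Gamma\ge-4c_0$ and $|\beta|\le C\ln R/R$. Indeed, $f$ is constant on normal bonds within $R$ of the wall. Beyond that distance, and along the wall, $F$ varies by at most $C/R$ per step.
3. At distance at least $3R-1$ from all walls, $\Gamma\ge c\ln R-C$ and $|\beta|\le C$. Indeed, the disc of radius $R$ does not contribute to $F$ there, so $|F|\le\delta-c\ln R$ by (C2), and (B3) applies.

At each site, either some adjacent bond has $|p_b|\ge0.9$ and (B2) applies, or $\Gamma\ge c\delta$ by Appendix B(i). Therefore

$$
\delta\langle g\rangle_{\rm b}+\langle\Gamma\rho^2\rangle\ge c\delta\langle\rho^4\rangle+\tfrac12\delta\langle g\rangle_{\rm b}+\left\langle\min(\Gamma,\Gamma/2)\,\rho^2\right\rangle .\tag{D2}
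$$

Half of the quartic term absorbs the remainder in (D1).

### 3. The quadratic terms

Truncate the sum in $D_\parallel$ at $|z|\le R$, and replace $V$ by $V_n$ in the segments. The error is at most $(C/R)\langle\rho^2\rangle$. Then $\mathcal Q=\langle q_x\rangle$, where $q_x$ depends only on $v$ within distance $R$ of $x$.

*Sites in a segment.* The sum of $q_x-\frac12\epsilon\rho_x^2$ over a segment is a quadratic form $\mathcal F$ in the values of $v$ on its window. It does not depend on $\delta$. Let $\Pi\ge0$ be the sum, over the bonds of the window, of the forms in Appendix B(ii) for normal bonds and of $|v-v'|^2$ for tangential bonds.

The kernel of $\Pi$ consists exactly of the modes (12). By the calculation in Sec. III C, on these modes

$$
\mathcal F\ge\tfrac14\left(\tfrac12\epsilon-o_R(1)\right)|v_0|^2,
$$

where $o_R(1)\to0$ as $R\to\infty$. So $\mathcal F$ is positive definite on the kernel of $\Pi$ for large $R$. In finite dimension this implies $\mathcal F+C_R\Pi\ge0$ (Finsler's lemma).

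By Appendix B(ii) and (iii), $\Pi$ summed over all windows is at most $C_R\langle g\rangle_{\rm b}+(C_R/\delta)\langle\rho^2\rangle$ per site. The first term is absorbed by $\frac12\delta\langle g\rangle_{\rm b}$ in (D2). With bound 2, the coefficient of $\rho^2$ left in the segments is at least

$$
\tfrac12\epsilon-4c_0-C\ln R/R-C_R/\delta\ge\tfrac14\epsilon .
$$

*Other sites far from walls.* If $x$ is at least $4R-1$ from all walls, $q_x$ involves only sites covered by bound 3. The total negative coefficient of $\rho^2$ at such a site is bounded independently of $R$, because $\sum|z|^{-3}<\infty$. For large $R$, the term $\Gamma/2\ge c\ln R-C$ absorbs it and leaves at least $\epsilon\rho^2$.

*Sites near defects.* All remaining negative terms involve sites within $300R$ of a defect, and are at least $-C_R\rho^2$ at each. With the other half of the quartic term,

$$
\tfrac12c\delta\rho^4-C_R\rho^2\ge\epsilon\rho^2-C_R'/\delta .
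$$

The density of these sites is at most $CR^2n_0$.

Adding the three cases gives

$$
E-I(\sigma)\ge\tfrac14\epsilon\langle\rho^2\rangle-\frac{C_R}\delta\,n_0 ,
$$

which is Eq. (14).
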